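# Pairs of Eisenstein classes and the critical values of Rankin–Selberg L-functions over an arbitrary number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Raghuram proved that ratios of successive critical values of Rankin–Selberg $L$-functions for $\mathrm{GL}(n)\times \mathrm{GL}(n')$ over a totally imaginary field are algebraic. We extend this to every number field. Under a regularity condition on each highest weight, we also treat individual critical values, including a central value that is the only critical value. We prove Galois invariance of vanishing, a cross-ratio formula and a law for twists. If the field contains a CM field, we prove a factorization into periods. The main tool is a rational pairing between two Eisenstein classes.

## Introduction

The main theorem of Raghuram [R] compares two successive critical values of one Rankin–Selberg $L$-function over a totally imaginary field. This article removes the hypothesis on the field, and then passes from ratios to individual values.

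Let $F$ be a number field of degree $d_F$, and let $F_1$ be its largest subfield that is CM or totally real. There are two cases.

1. **CM**: $F_1=F_0(\sqrt D)$ is a CM field, with $F_0$ totally real. Put $\Delta_F=N_{F_0/\mathbb Q}(D)^{[F:F_1]/2}$.
2. **TR**: $F_1$ is totally real, as happens whenever $F$ has a real place. Put $\Delta_F=1$.

Call a cuspidal representation $\pi$ of $\mathrm{GL}_n(\mathbb A_F)$ *cohomological* if $\pi\otimes|\det|^{(1-n)/2}$ occurs in cuspidal cohomology. With this shift, critical points are integers, and the conjugate ${}^\gamma\pi$ by $\gamma\in\mathrm{Aut}(\mathbb C)$ has the conjugate Satake parameters. Write $\pi(k)=\pi\otimes|\det|^k$.

At an embedding $\tau:F\to\mathbb C$, the parameter of $\pi$ restricts to $\bigoplus_i z^{p_i}\bar z^{q_i}$ on $\mathbb C^\times$. The integers $\ell_i^\tau=p_i-q_i$ depend only on $\tau|_{F_1}$. If $n$ is odd, the parameter at a real place $v$ has a unique one-dimensional summand $x\mapsto \epsilon_v(x)x^p$, with $\epsilon_v$ a sign character. Put $\epsilon_\pi=(\epsilon_v)_v$.

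Let $\pi,\pi'$ be cohomological cuspidal representations of ranks $n,n'$. If $F$ is totally real, assume that $nn'$ is even. All $L$-functions omit the archimedean factors. For an expression $x$ in $L$-values and Gauss sums, $x^\gamma$ denotes the same expression with every representation and character conjugated by $\gamma$. We write
$$x\sim y\quad\text{if}\quad y^\gamma\neq0\ \text{ and }\ \gamma(x/y)=x^\gamma/y^\gamma\ \text{ for all }\gamma .$$
In that case $x/y$ lies in the compositum of the rationality fields involved.

**Theorem A.** *Let $F$ be any number field, and let $m,m+1$ be critical for $L(s,\pi\times\pi')$.*

(i) *The vanishing of $L(s,\pi\times\pi')$ at $m$, or at $m+1$, is invariant under $\mathrm{Aut}(\mathbb C)$.*

*Assume that $L(m+1,\pi\times\pi')\ne0$, and put*
$$\mathcal R(m,\pi,\pi')=(2\pi i)^{d_Fnn'/2}\,\Delta_F^{nn'}\,\frac{L(m,\pi\times\pi')}{L(m+1,\pi\times\pi')}.$$

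(ii) *If $F$ is totally imaginary, or if $n$ and $n'$ are both even, then $\mathcal R(m,\pi,\pi')\sim1$.*

(iii) *Suppose that $F$ has a real place and $n'$ is odd. Let $(\pi'',m'')$ satisfy the same hypotheses as $(\pi',m)$, with $\epsilon_{\pi''(m'')}=\epsilon_{\pi'(m)}$ and $\mathcal R(m'',\pi,\pi'')\neq0$. Then $\mathcal R(m,\pi,\pi')\sim\mathcal R(m'',\pi,\pi'')$.*

For individual values we need the following condition.

**(R)** The highest weights of $\pi$ and $\pi'$ are regular: $|\ell_i^\tau-\ell_j^\tau|\ge4$ for $i\ne j$, and likewise for $\pi'$. In the **TR**-case, at least one of $\pi,\pi'$ has no $\ell_i^\tau$ equal to $2$ or $3$.

The last requirement is automatic if $n$ or $n'$ is odd. Condition (R) does not restrict the relative position of the two weights.

In the **CM**-case, periods are defined as follows. Fix a CM type $\Phi$ of $F_1$. An integer $\ell$ has *position* $i$ at $\nu\in\Phi$, relative to $\pi$, if $\ell_k^\nu+\ell>0$ for exactly $i$ indices $k$. Choose algebraic Hecke characters $\lambda_0$ and $\lambda_{\nu,i}$, for $1\le i\le n$, such that:

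- $0$ is a non-central critical point for the twist of $\pi$ by each of them;
- $\lambda_0$ has position $0$ everywhere;
- $\lambda_{\nu,i}$ has position $i$ at $\nu$ and position $0$ elsewhere.

They exist by (R). Let $\xi$ be a *model* of $\pi$, that is, an isobaric sum of algebraic Hecke characters with $\xi_\infty=\pi_\infty$. Put
$$P_0(\pi)=\frac{L(0,\pi\otimes\lambda_0)}{L(0,\xi\otimes\lambda_0)},\qquad P_{\nu,i}(\pi)=P_0(\pi)^{-1}\frac{L(0,\pi\otimes\lambda_{\nu,i})}{L(0,\xi\otimes\lambda_{\nu,i})}.$$
Let $s_i^\nu$ be the number of the integers $\ell_j'^{\,\nu}$ of $\pi'$ that have position $i$. Define $\xi'$, $P_0(\pi')$, $P_{\nu,j}(\pi')$ and $s_j'^{\,\nu}$ symmetrically.

**Theorem B.** *Let $F$ be any number field, let $\pi,\pi'$ satisfy* (R), *and let $m$ be any critical point.*

(i) *$L(m,\pi\times\pi')=0$ if and only if $L(m,{}^\gamma\pi\times{}^\gamma\pi')=0$.*

(ii) *Let $\pi_1,\pi_1'$ be cuspidal, with the same archimedean components as $\pi,\pi'$. If the right side is nonzero, then*
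$$L(m,\pi\times\pi')\,L(m,\pi_1\times\pi_1')\sim L(m,\pi\times\pi_1')\,L(m,\pi_1\times\pi').$$

(iii) *Let $\chi$ be a Hecke character of finite order with $\chi_\infty=1$. If $L(m,\pi\times\pi')\ne0$, then*
$$L(m,(\pi\otimes\chi)\times\pi')\sim\mathcal G(\chi)\,L(m,\pi\times\pi'),$$
*where $\mathcal G(\chi)$ is the following algebraic number. In the* **TR**-*case it is the power $G(\chi)^{nn'/2}$ of the Gauss sum. In the* **CM**-*case it is $\prod_{k=1}^{nn'}L(0,\phi_k\chi)/L(0,\phi_k)$. Here the $\phi_k$ are any algebraic Hecke characters having $0$ as a non-central critical point, such that for every $\tau$*
$$\#\{k:\ell^\tau(\phi_k)>0\}=\#\{(i,j):\ell_i^\tau+\ell_j'^{\,\tau}>0\}.$$

(iv) *In the* **CM**-*case there are models with $L(m,\xi\times\xi')\ne0$, and for any such models*
$$L(m,\pi\times\pi')\sim L(m,\xi\times\xi')\,P_0(\pi)^{n'}P_0(\pi')^{n}\prod_{\nu\in\Phi}\ \prod_{i=1}^nP_{\nu,i}(\pi)^{s_i^\nu}\prod_{j=1}^{n'}P_{\nu,j}(\pi')^{s_j'^{\,\nu}}.$$

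Part (iv) has the shape expected from Deligne's conjecture. Its first factor is a product of critical Hecke $L$-values, for which that conjecture is known [Ku]. Since $F$ is arbitrary, non-abelian twists also become accessible.

**Corollary.** *Let $F$ be totally imaginary, let $\pi,\pi'$ satisfy* (R), *and let $m$ be a non-central critical point. For every Artin representation $\varrho$ of $F$ with nilpotent image,*
$$L(m,\pi\times\pi'\otimes\varrho)\in\overline{\mathbb Q}^{\times}\cdot L(m,\pi\times\pi')^{\dim\varrho}.$$

To prove Theorem B, we add characters and dihedral representations to $\pi$ and $\pi'$ until the two isobaric sums have ranks $N+1$ and $N$ and interlacing weights. A combinatorial lemma does this so that all the new $L$-values are non-central, hence nonzero. The Rankin–Selberg integral of the two resulting Eisenstein series diverges. We make it converge with a Hecke operator for $\mathrm{GL}_N$, and prove its rationality in cohomology relative to a part of the Borel–Serre boundary (Theorem 4.1).

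Theorem A is due to Raghuram [R] for totally imaginary fields, following Harder for $n=n'=1$, and to Harder–Raghuram [HR] for totally real fields. Its new case is mixed signature, and the proof uses [R].

The closest predecessor of Theorem B is due to Chen [Ch]. He conjectured the cross-ratio formula over $\mathbb Q$ and proved it when $nn'$ is even and the two infinity types together are $6$-regular, with a further lower bound on their parameters. The idea of separating the variables through the period of a possibly non-tempered isobaric sum is his; he pairs that sum with a cusp form. Auxiliary Eisenstein classes go back to Mahnkopf [Ma]. Over CM fields, factorizations under self-duality, regularity or non-vanishing hypotheses appear in [Lin], [GHL] and [GS]. For $|n-n'|\le1$ and balanced weights, see [LLS] and [JLLS]. For central vanishing in the self-dual totally real case, see [CK]. The analytic regularization of the period of two Eisenstein series is due to Ichino–Yamana [IY]. Our archimedean input is a non-vanishing theorem of Jin–Liu–Sun [JLS].

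One would like Theorem B without (R). We do not prove this, and §5.6 explains the obstruction. We also do not identify $P_{\nu,i}(\pi)$ with periods of a motive.

## 1. Preliminaries

### 1.1. Exponents and critical points

Call the pairs $(p_i,q_i)\in\mathbb Z^2$ the *exponents* of $\pi$ at $\tau$. The $p_i$ are distinct, and the exponents at $\bar\tau$ are the $(q_i,p_i)$.

By Clozel [Cl, Thm. 3.13, Lem. 4.9], the *purity weight* $w=p_i+q_i$ is independent of $i$ and $\tau$. Moreover ${}^\gamma\pi$ is cohomological cuspidal, and its exponents at $\gamma\tau$ are those of $\pi$ at $\tau$. Hence the exponents depend only on $\tau|_{F_1}$; the argument of [R, §2.3] applies to any $F$. In the **TR**-case the set $\{\ell_i^\tau\}$ is therefore symmetric about $0$.

From the $\Gamma$-factors, $m$ is critical exactly when
$$(p+p'+m-\tfrac12)(q+q'+m-\tfrac12)<0\tag{1.1}$$
for all exponents $(p,q)$ of $\pi$ and $(p',q')$ of $\pi'$ at every $\tau$. The centre is $(1-w-w')/2$.

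If a critical point exists, then $\pi'$ is not a twist of $\pi^\vee$ by a power of the norm, so $L(s,\pi\times\pi')$ is entire. Non-central critical values are nonzero, by [JS1], [Sh] and the functional equation.

In our normalization the local Langlands correspondence commutes with $\mathrm{Aut}(\mathbb C)$ [He, §7]. So $\gamma$ conjugates each local $L$-factor, as a rational function of $q_v^{-s}$, and preserves conductors.

### 1.2. Monomial representations

In the **CM**-case, put $K=F$ and call the algebraic Hecke characters *elementary*. In the **TR**-case, put $K=F(\sqrt{-1})$. There, call *elementary* the algebraic Hecke characters of $F$ and the cohomological cuspidal representations of $\mathrm{GL}_2$ induced from Hecke characters of $K$. An isobaric sum of elementary representations is *monomial*.

A CM field has Hecke characters of every infinity type of constant weight. Apply this to $F_1$ or $F_1(\sqrt{-1})$, and compose with the norm. This gives elementary representations with any purity weight $w$ and any integers $\ell^\tau\equiv w \pmod 2$ depending only on $\tau|_{F_1}$, subject to the following rules. In the **CM**-case, $\ell^{\bar\tau}=-\ell^\tau$. In the **TR**-case, one has pairs $\pm\ell^\tau\ne0$, or a character with $\ell=0$.

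Finite-order characters exist with prescribed finite-order components at finitely many places, so signs can be prescribed too. Thus every $\pi$ has a *model*: a monomial $\xi$ with $\xi_\infty=\pi_\infty$.

**Lemma 1.1.** *Let $\phi_1,\dots,\phi_r$ be algebraic Hecke characters of $K$ for which $0$ is critical. There is a character $\eta$ of finite order with $L(0,\phi_k\eta)\ne0$ for all $k$.*

*Proof.* We use the $p$-adic interpolation theorem of Kings–Sprang [KS]. Let $\Psi$ be a CM type of $K$ lifted from a CM subfield, $\mathsf p$ a prime that splits completely in $K$, and $\mathfrak f$ an ideal prime to $\mathsf p$. There is a bounded measure $\mu$ on the ray class group of conductor $\mathfrak f\mathsf p^\infty$ with the following property. Suppose $\phi$ has conductor dividing $\mathfrak f\mathsf p^\infty$, and its exponents satisfy $p\ge1$ and $q\le0$ on $\Psi$. Then the integral of the $\mathsf p$-adic avatar $\hat\phi$ is the product of $L(0,\phi)$, nonzero periods and constants, and finitely many factors $1-\phi(\varpi_v)^{\pm1}q_v^{j}$ with $|j|\le1$.

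Take $\mathsf p$ prime to all the conductors. Let $\Gamma\cong\mathbb Z_{\mathsf p}^d$ be the torsion-free quotient of the ray class group of conductor $\mathsf p^\infty$. Each $\phi_k$ determines a type $\Psi$ and a measure $\mu$. Let $\mu_k$ be the push-forward of $\hat\phi_k\mu$ to $\Gamma$.

Take a character with exponents $(1,0)$ on $\Psi$. A sufficiently large and divisible power $\phi$ of it has an avatar that factors through $\Gamma$. The value $L(0,\phi_k\phi)$ is an absolutely convergent Euler product, and the extra factors are nonzero by comparison of absolute values. Hence $\mu_k\neq0$.

Bounded measures on $\Gamma$ form an integral domain. So $\mu_1*\dots*\mu_r$ is nonzero, and it is nonzero on some character $\eta$ of finite order. ∎

Let $\xi,\xi'$ be models, with $\xi$ of even rank in the **TR**-case. Then $L(s,\xi\times\xi')$ is a product of Hecke $L$-functions of $K$. Twisting the characters that define $\xi$ by $\eta$, we can arrange that $L(m,\xi\times\xi')\ne0$ for finitely many $\xi'$ and critical $m$ at once.

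### 1.3. Reciprocity factors

Fix $\gamma\in\mathrm{Aut}(\mathbb C)$ from now on. If $x$ and $x^\gamma$ are nonzero, put $[x]=\gamma(x)/x^\gamma$.

Let $\psi$ be the standard additive character of $F\backslash\mathbb A_F$. Define $u\in\hat{\mathbb Z}^\times$ by $\gamma(\psi(x))=\psi(ux)$ on finite adeles. For a Hecke character $\omega$ put $\kappa(\omega)=\gamma(\omega(u))$. Gauss sums are normalized as usual, so that $[G(\chi)]=\kappa(\chi)$.

We write $x\approx y$ if $x=cy$, where $c\neq0$ depends only on $F$, $\gamma$, the signs, and the archimedean components of the representations named in the statement. In particular, *$c$ does not depend on how those representations split into cuspidal summands*.

## 2. The cohomology of $\mathrm{GL}_N$ attached to an isobaric sum

### 2.1. Staircases

A *staircase* is an isobaric sum $\Pi=\pi_1\boxplus\dots\boxplus\pi_k$ of cohomological cuspidal representations such that, at every $\tau$, any two of its exponents satisfy
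$$(p-p^*)(q-q^*)<0 .$$
By (1.1), this says that $0$ and $1$ are critical for every $L(s,\pi_i\times\pi_j^\vee)$ with $i\neq j$. A staircase is *pure* if its summands have the same purity weight.

Let $N$ be the rank, and order the summands so that $w_1\ge\dots\ge w_k$. Put
$$I(\Pi)=\mathrm{Ind}(\pi_1\otimes\dots\otimes\pi_k)\otimes|\det|^{(1-N)/2}.$$
If $\Pi=\Pi_1\boxplus\Pi_2$ respects the order and $\Pi_1$ has rank $n_1$, then in terms of unnormalized induction
$$I(\Pi)={}^{\rm a}\mathrm{Ind}\big(I(\Pi_1)\otimes I(\Pi_2(-n_1))\big).\tag{2.1}$$

*Archimedean places.* The representation $I(\Pi)_\infty$ is irreducible by [CS, Prop. 5.3], and it is generic. Let $V=V(\Pi)$ be the irreducible algebraic representation whose dual has the same infinitesimal character. For a character $\epsilon$ of $\pi_0(F_\infty^\times)$, put $V_\epsilon=V\otimes(\epsilon\circ\det)$. Let $C_N$ be the standard maximal compact subgroup of $\mathrm{GL}_N(F_\infty)$, and put
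$$b_N=r_1\lfloor N^2/4\rfloor+r_2N(N-1)/2,$$
where $(r_1,r_2)$ is the signature of $F$.

By Delorme's lemma [BW, III.3.3], $H^{b_N}(\mathfrak g,C_N\mathbb R_{>0};I(\Pi)_\infty\otimes V_\epsilon)$ is a line if $\epsilon$ is *permissible*; see also [JLS, §1.1]. For even $N$ every $\epsilon$ is permissible. For odd $N$ only $\epsilon_\Pi$ is, as the central character shows.

*Finite places.* The real exponents of a unitary generic representation lie in $(-\frac12,\frac12)$. So any two essentially square-integrable factors of $I(\Pi)_v$ that are out of Langlands order have real exponents differing by less than $1$. Such factors are unlinked and can be interchanged. Thus $I(\Pi)_v$ is a standard module. It has a unique Whittaker functional up to scalars, and is isomorphic to its Whittaker model [JS2]. Let $\mathcal W(\Pi)$ be the Whittaker model of the finite part of $I(\Pi)$.

*Eisenstein series.* Normalized local intertwining operators on unitary generic data are holomorphic and nonzero on the closed positive chamber [MW1, I.10]. The normalizing factors are holomorphic at our point, since $L(s,\pi_i\times\pi_j^\vee)$ is entire and $L(1,\pi_i\times\pi_j^\vee)\ne0$ for $i<j$. So the Eisenstein series are holomorphic there.

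They map $I(\Pi)$ isomorphically onto a space $\mathcal A(\Pi)$ of automorphic forms. By the functional equation, this space is independent of the order of summands of equal purity weight. The Whittaker coefficient is a nonzero multiple of the product of the local Jacquet integrals [Sh].

By [MW2, II.1.7], the constant term along the standard parabolic of type $(a,N-a)$ lies in
$$\bigoplus{}^{\rm a}\mathrm{Ind}\big(\mathcal A(\Pi_J)\otimes\mathcal A(\Pi_{J^c}(-a))\big).\tag{2.2}$$
The sum is over the splittings $\Pi=\Pi_J\boxplus\Pi_{J^c}$ with $\Pi_J$ of rank $a$.

### 2.2. Cohomology in the bottom degree

Put
$$\tilde X_N=\mathrm{GL}_N(F)\backslash \mathrm{GL}_N(\mathbb A_F)/C_NK_f,\qquad X_N=\tilde X_N/\mathbb R_{>0}.$$
Levels $K_f$ are neat, and we pass to the limit over $K_f$ when convenient. The *$\Pi$-part* of a cohomology group is the generalized eigenspace for the Hecke eigenvalues of $I(\Pi)$ at almost all places.

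For a standard parabolic $R$ with Levi factor $\prod\mathrm{GL}_{m_j}$, the cohomology of the Borel–Serre stratum is
$$H^q(\partial_RX_N,V_\epsilon)=\bigoplus_{y}{}^{\rm a}\mathrm{Ind}\ H^{q-l(y)}\Big(\prod X_{m_j},V_{y,\epsilon}\Big).\tag{2.3}$$
Here $y$ runs over the Kostant representatives, and $V_y$ is the corresponding summand of $H^\bullet(\mathfrak u_R,V)$. The decomposition commutes with $\gamma$; see [HR, Ch. 4] and [R, §2.6].

**Proposition 2.1.** *Let $\Pi$ be a staircase of rank $N$.*

(i) *The $\Pi$-part of $H^q(X_N,V_\epsilon)$ is zero for $q<b_N$. For $q=b_N$ it is $H^{b_N}(\mathfrak g,C_N\mathbb R_{>0};\mathcal A(\Pi)\otimes V_\epsilon)$.*

(ii) *The $\Pi$-part of $H^q(\partial_RX_N,V_\epsilon)$ is zero for $q<b_N$.*

*Proof.* We first count degrees. Distribute the summands of $\Pi$ among the blocks of a parabolic $R$. Only one Kostant representative $y$ matches the infinitesimal characters. Its length counts, over all $\tau$, the pairs of exponents in different blocks whose first coordinates are in the wrong order.

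The involution $(\tau,p,q)\mapsto(\bar\tau,q,p)$ reverses the order of every such pair. Hence $l(y)=\frac12\dim_{\mathbb R} U_R(F_\infty)$. If $F$ has a real place, at most one block has odd rank, because two exponents of the form $(p,p)$ violate the staircase condition. Therefore
$$l(y)+\sum_jb_{m_j}=b_N.\tag{2.4}$$

By Franke and Franke–Schwermer ([Fr, Thm. 18], [FS, Thms. 1.4, 2.3]), $H^\bullet(X_N,V_\epsilon)$ is a direct sum over cuspidal supports. Each summand is the relative Lie algebra cohomology of the span of the Laurent coefficients of the corresponding Eisenstein series, taken in the closed positive chamber. By [JS1, II, Thm. 4.4], the $\Pi$-part is the summand with support $\{\pi_i\}$.

Our series are holomorphic. Their Taylor coefficients span a copy of the representation induced from $\pi_1\otimes\dots\otimes\pi_k\otimes\mathcal S$, twisted as in $I(\Pi)$. Here $\mathcal S$ is the algebra of polynomials on $\mathfrak a_P/\mathfrak a_G$, for the inducing parabolic $P$. Indeed, the inverse map is the $(\pi_1,\dots,\pi_k)$-component of the constant term, since no two $\pi_i$ are norm twists of each other.

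The $\mathfrak a_P/\mathfrak a_G$-cohomology of $\mathcal S$ consists of the constants in degree $0$. So Delorme's lemma and (2.4) give (i).

For (ii), the same two theorems show that the $\Pi$-part of (2.3) comes from distributions of the $\pi_i$ among the blocks. Each block is a staircase. Apply (i) to each block and use (2.4). ∎

### 2.3. Betti–Whittaker reciprocity factors

Fix a cocycle generating the line of §2.1, in the archimedean Whittaker model. Fix also a $\gamma$-linear $\mathrm{GL}_N(F)$-isomorphism $V(\Pi)\to V({}^\gamma\Pi)$. Both choices are to depend only on $(\Pi_\infty,\epsilon)$.

Each $W\in\mathcal W(\Pi)$ now gives a closed form $\Omega_\Pi(W)$ on $X_N$, with class $\Theta_\Pi(W)$. By Proposition 2.1, $\Theta_\Pi$ is an isomorphism onto the $\Pi$-part in degree $b_N$.

Put $t_N=\mathrm{diag}(u^{1-N},\dots,u^{-1},1)$ and ${}^\gamma W(g)=\gamma(W(t_Ng))$. Both $W\mapsto{}^\gamma W$ and $\Theta_{{}^\gamma\Pi}^{-1}\circ\gamma\circ\Theta_\Pi$ are $\gamma$-linear equivariant injections into the space of $\psi$-Whittaker functions. By uniqueness of the Whittaker functional they are proportional. So there is $\beta^\epsilon(\Pi)\in\mathbb C^\times$ with
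$$\gamma\,\Theta_\Pi(W)=\beta^\epsilon(\Pi)\,\Theta_{{}^\gamma\Pi}({}^\gamma W).\tag{2.5}$$

Let $\chi$ be an algebraic Hecke character. Multiplication by $\chi\circ\det$ is cup product with a class of degree $0$, and $\det t_N=u^{-N(N-1)/2}$. Hence, as in [RS],
$$\beta^{\epsilon\epsilon_\chi}(\Pi\otimes\chi)\approx\kappa(\chi)^{N(N-1)/2}\beta^\epsilon(\Pi),\tag{2.6}$$
with equality if $\chi_\infty=1$. For $\chi=|\cdot|$ we have $\kappa(\chi)=1$ and $\epsilon_\chi=\mathrm{sgn}$.

Part (i) below is a form of a relation used in [Ma], [Lin] and [Ch]. Part (ii) follows the argument of [HR] and [R], with the archimedean constant left undetermined.

**Proposition 2.2.** *Let $\Pi=\Pi_1\boxplus\Pi_2$ be a staircase, with $\Pi_i$ of rank $n_i$, and let $\epsilon$ be permissible. Assume that every purity weight in $\Pi_1$ is at least every purity weight in $\Pi_2$. Put $B=\beta^\epsilon(\Pi_1)\beta^\epsilon(\Pi_2(-n_1))$.*

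(i) *$\beta^\epsilon(\Pi)\approx B\,\kappa(\omega_{\Pi_2})^{n_1}\,[L(1,\Pi_1\times\Pi_2^\vee)]$.*

(ii) *Suppose that $\Pi_1$ and $\Pi_2$ are pure, and put $R=L(0,\Pi_1\times\Pi_2^\vee)/L(1,\Pi_1\times\Pi_2^\vee)$. Then*
$$\gamma(R)\approx\frac{\beta^\epsilon(\Pi_1)\,\beta^\epsilon(\Pi_2(-n_1))}{\beta^\epsilon(\Pi_1(-n_2))\,\beta^\epsilon(\Pi_2)}\,R^\gamma .$$

*Proof.* Let $P$ and $Q$ be the standard parabolics of types $(n_1,n_2)$ and $(n_2,n_1)$. Put
$$\mathcal I={}^{\rm a}\mathrm{Ind}\big(\mathcal W(\Pi_1)\otimes\mathcal W(\Pi_2(-n_1))\big),\qquad({}^\gamma f)(g)={}^\gamma(f(g)).$$
By (2.3) and (2.4), the maps $\Theta$ of the two blocks identify $\mathcal I$ with a summand of $H^{b_N}(\partial_PX_N,V_\epsilon)$. Call this identification $\Theta_P$. The summand is cut out by Hecke eigenvalues of the Levi factor. So the map $r_P$, given by restriction followed by projection to it, commutes with $\gamma$.

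By (2.5), $\gamma\Theta_P(f)\approx B\,\Theta_P({}^\gamma f)$. The implied constant comes from identifying $V_y$ with the product of the coefficient systems of the blocks. Define $\Theta_Q$ and $r_Q$ in the same way.

Let $\mathcal E(f)$ be the class of the Eisenstein series built from $f$ and a fixed archimedean generator. Restriction to a stratum is computed by the constant term, so $r_P\mathcal E(f)\approx\Theta_P(f)$. By Proposition 2.1, $r_P$ is then injective on the $\Pi$-part. Hence
$$\gamma\,\mathcal E(f)\approx B\,\mathcal E({}^\gamma f).\tag{2.7}$$

(i) Let $f$ be a pure tensor that is normalized spherical outside a large finite set $S$. Then
$$\mathcal E(f)\approx L^S(1,\Pi_1\times\Pi_2^\vee)^{-1}\,\Theta_\Pi(Jf).$$
Here $Jf$ is normalized spherical outside $S$, and is given at $v\in S$ by the Jacquet integral over $U_Q(F_v)$.

That integral stabilizes on compact subgroups, so it is a finite sum with rational volumes. Since $t_N=\mathrm{diag}(u^{-n_1}t_{n_2},t_{n_1})$, conjugating the variable of integration by $t_N$ gives
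$${}^\gamma(Jf)=\kappa(\omega_{\Pi_2})^{-n_1}J({}^\gamma f).$$
The local factors at $S$ are finite at $s=1$ and are conjugated by $\gamma$. Comparing (2.5) with (2.7) proves (i).

(ii) By Langlands's constant term formula,
$$r_Q\mathcal E(f)\approx R\,\Theta_Q(\mathcal Nf).$$
Here $\mathcal N$ is the product over the finite places of the standard intertwining operators, each divided by its ratio of local $L$-factors. By [MW1, I.10], $\mathcal N$ is defined and nonzero. The archimedean operator is also defined and nonzero, because $0$ and $1$ are critical. By irreducibility it is an isomorphism.

On a flat section, the local intertwining integral is a Laurent series in $q_v^{-s}$ whose coefficients are finite sums with rational volumes. So $\mathcal N$ commutes with $\gamma$. Now apply $r_Q$ to (2.7), for an $f$ with $\mathcal Nf\neq0$. ∎

Part (ii) also holds when $\Pi_1$ has the smaller purity weight, provided $L(1,\Pi_1\times\Pi_2^\vee)\ne0$. To see this, apply it to $(\Pi_2,\Pi_1)$ and use the functional equation. This inverts $R$, up to an archimedean constant and an integral power of the conductor.

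## 3. A combinatorial lemma

Let $\Pi,\Pi'$ be isobaric sums. At each $\tau$, draw the exponents of $\Pi$ as *black* points. For each exponent $(p',q')$ of $\Pi'$, draw the *white* point $(\frac12-p',\frac12-q')$.

We use the coordinates $\ell=p-q$ and *height* $h=p+q$. Black points satisfy $\ell\equiv h \pmod 2$, and white points satisfy $\ell\not\equiv h\pmod 2$. Two points are *apart* if their values of $\ell$ differ by more than their heights do.

By (1.1), $0$ is critical for a pair of cuspidal summands exactly when their black and white points are apart. It is central exactly when their heights agree.

Call $(\Pi,\Pi')$ *interlaced* if, at every $\tau$, the points ordered by $\ell$ alternate in colour, begin and end with black, and are consecutively apart. Then all the points are pairwise apart. So $\Pi$ and $\Pi'$ are staircases, of ranks $N+1$ and $N$, and $0$ is critical.

Let $\pi,\pi'$ be pure staircases, with heights $h=w$ and $h'=1-w'$. A *completion* of $(\pi,\pi')$ is a pair $(\alpha,\alpha')$ of monomial representations, with summands of regular highest weight, such that:

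- $(\pi\boxplus\alpha,\pi'\boxplus\alpha')$ is interlaced;
- $0$ is non-central for every factor of $L(s,\pi\times\alpha')$, $L(s,\alpha\times\pi')$ and $L(s,\alpha\times\alpha')$.

**Lemma 3.1.** *Assume* (R), *and that $0$ is critical for $L(s,\pi\times\pi')$. In the* **TR**-*case with $n,n'$ both even, assume also that $|h-h'|\le2$. Then a completion exists.*

*Proof.* Choose $a'\in\{h\pm1\}$ and $a\in\{h'\pm1\}$ with $a\ne a'$. New black points will have height $a$, and new white points height $a'$. This gives the non-centrality.

Suppose two consecutive points both belong to $\pi$, at $\ell_1<\ell_2$. Insert the white point $(\ell_2-2,a')$. It has the right parity, and it is apart from both neighbours because $\ell_2-\ell_1\ge4$. Between consecutive points of $\pi'$, insert the black point $(\ell_2-2,a)$ in the same way.

*The* **CM**-*case.* Do this at each $\nu\in\Phi$. If the first point is white, add a black point far to the left. Then add widely spaced points of alternating colours on the right, until there are $2N+1$ points. Use the same large $N$ for all $\nu$, and the mirror image at $\bar\nu$. By §1.2, the new points are the points of $N+1-n$ black and $N-n'$ white Hecke characters.

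*The* **TR**-*case with one rank odd.* There is a point at $\ell=0$, of the same colour for all $\tau$. Make the insertions on $\ell\ge0$. Extend to $N$ points with $\ell>0$, choosing the parity of $N$ so that the last point is black. Then reflect in $\ell=0$. The new points come from dihedral representations, and they have $|\ell|\geq2$.

*The* **TR**-*case with both ranks even.* Suppose that all points of $\pi$ have $|\ell|\ge4$. Otherwise $\pi'$ has this property, and we exchange the colours and parities in what follows.

Choose $a'$ with $|a'-h'|\le1$. There is then an even $h_0$ with
$$|h_0-h'|\in\{1,2\},\qquad|h_0-a'|\in\{1,2\}.$$
Add the black point $(0,h_0)$, which comes from a character, and proceed as in the previous case.

After the insertions, the neighbour of this point is white, has $\ell\ge2$, and has height $h'$ or $a'$. For points of opposite colours, the differences in $\ell$ and in height have opposite parity. So the two points are apart. ∎

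Two supplements in the **CM**-case will be needed. First, the construction also works when $\pi$ or $\pi'$ is absent, that is, has rank $0$. Second, if $n'=1$, new black points occur only far out at the ends, so $a$ may be any height different from $a'$ and $h'$. Hence two characters with the same positions relative to $\pi$ have a common completion.

## 4. The Rankin–Selberg pairing of two Eisenstein classes

Write $\mathrm{Sat}_v$ for the multiset of Satake parameters at $v$.

**Theorem 4.1.** *Let $(\Pi,\Pi')$ be interlaced, of ranks $N+1$ and $N\geq1$. Assume:*

**(D)** *For each cuspidal summand $\rho$ of $\Pi$ and each $j\in\{0,1\}$, there is a finite place $v$, unramified for $F$, $\Pi$ and $\Pi'$, with $\mathrm{Sat}_v(\rho(-j))\not\subset\mathrm{Sat}_v(\Pi'^\vee)$.*

*Let $\epsilon$ be the sign of whichever of $\Pi,\Pi'$ has odd rank. Then*
$$\gamma\big(L(0,\Pi\times\Pi')\big)\approx\beta^\epsilon(\Pi)\,\beta^\epsilon(\Pi')\,\kappa(\omega_{\Pi'})\,L(0,{}^\gamma\Pi\times{}^\gamma\Pi').$$

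The proof occupies this section. Put $G=\mathrm{GL}_{N+1}$, and embed $H=\mathrm{GL}_N$ in the upper left corner.

### 4.1. Removing constant terms

Let $T$ be in the spherical Hecke algebra of $H(F_v)$. Let $\hat T(Z)$ be its eigenvalue on the unramified principal series with Satake multiset $Z$, twisted by $|\det|^{(1-N)/2}$. This identifies the Hecke algebra, over $\mathbb Q$, with the symmetric Laurent polynomials.

The multisets containing a given one form a Zariski closed set. So, at the place given by (D), there is $T_{\rho,j}$ with
$$\hat T_{\rho,j}(Z)=0\ \text{ whenever } Z\supset\mathrm{Sat}_v(\rho(-j)),\qquad \hat T_{\rho,j}(\mathrm{Sat}_v(\Pi'^\vee))=1 .$$
Let $T$ be the product of all the $T_{\rho,j}$, and $S_0$ the set of places used. Then ${}^\gamma T=\gamma\circ T$ has the same properties for $({}^\gamma\Pi,{}^\gamma\Pi')$.

Let $\mathcal F$ be the set of the stabilizers in $G$ of the subspaces
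$$\langle e_1,\dots,e_a\rangle\quad\text{and}\quad\langle e_1,\dots,e_{N-a},e_{N+1}\rangle,\qquad1\le a\le N .$$
In both families the Levi factor has a block $\mathrm{GL}_a$ contained in $H$.

**Lemma 4.2.** *Let $\varphi\in\mathcal A(\Pi)$ be spherical at $S_0$, and let $P\in\mathcal F$. Then the constant term $(T\varphi)_P(g)$ vanishes whenever $g_v\in P(F_v)H(F_v)$ for all $v\in S_0$.*

*Proof.* By (2.2), $\varphi_P$ is a sum of terms $\phi$ indexed by sub-sums $\Pi_J$ of rank $a$. On such a term, the block $\mathrm{GL}_a$ has the Hecke eigenvalues of $I(\Pi_J)$ in the first family, and of $I(\Pi_J(a-N-1))$ in the second. Put $j=0$ and $j=1$ respectively. Choose a summand $\rho$ of $\Pi_J$, and let $v$ be the place of $T_{\rho,j}$.

Let $x\in G(\mathbb A_F)$ have $x_v\in P(F_v)$. The function $h\mapsto\phi(xh)$ on $H(F_v)$ is right spherical, and left invariant under the unipotent radical of $P\cap H$. On such functions, $T_{\rho,j}$ acts through its Satake image in the Hecke algebra of $\mathrm{GL}_a\times\mathrm{GL}_{N-a}$.

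The first factor acts by the character just described. By (2.1), applied to $H$, what remains is the Laurent polynomial
$$Z'\mapsto\hat T_{\rho,j}\big(\mathrm{Sat}_v(\Pi_J(-j))\cup Z'\big),$$
which is zero. So $T_{\rho,j}\phi$ vanishes wherever $g_v\in P(F_v)H(F_v)$. The other factors of $T$ preserve this property. ∎

### 4.2. A class with compact support

Let $W\in\mathcal W(\Pi)$ be spherical at $S_0$, and put $\Omega=\Omega_\Pi(TW)$. Take a factorizable level $K_f$ fixing $TW$, and a level for $H$ contained in it. Let $\iota:\tilde X_N\to X=X_{N+1}$ be the natural map, and write $b=b_{N+1}$.

The closed boundary hypersurfaces of the Borel–Serre compactification $\bar X$ are indexed by the $G(F)$-orbits of pairs $(P,g_fK_f)$, with $P$ a maximal parabolic. Call a hypersurface *good* if it has a representative with $P\in\mathcal F$ and $g_v\in P(F_v)H(F_v)$ for all $v\in S_0$.

Remove all the other closed hypersurfaces from $\bar X$. The result is a manifold with corners $Y$ with interior $X$. Hecke correspondences away from $S_0$ act on $(Y,\partial Y)$.

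**Lemma 4.3.**

(a) *The map $H^b(Y,\partial Y;V_\epsilon)\to H^b(X,V_\epsilon)$ is injective on $\Pi$-parts.*

(b) *The form $\Omega$ defines a class $\tilde\Omega$ in the $\Pi$-part of $H^b(Y,\partial Y;V_\epsilon)$ that lifts $\Theta_\Pi(TW)$.*

(c) *There is a pull-back $\iota^*:H^b(Y,\partial Y;V_\epsilon)\to H_c^b(\tilde X_N,V_\epsilon)$ that commutes with $\gamma$. The Poincaré pairing of $\iota^*\tilde\Omega$ with a closed form $\Omega'$ of moderate growth is $\int\iota^*\Omega\wedge\Omega'$.*

*Proof.* (a) For $1\le a\le N$, let $Z_a\subset\partial Y$ be the union of the good hypersurfaces of type $(a,N+1-a)$. These sets form a closed cover of $\partial Y$.

Distinct hypersurfaces of the same type are disjoint. So each intersection of the $Z_a$ is a manifold with corners, whose interior is a Hecke-stable union of components of a stratum $\partial_RX$. Its cohomology is a Hecke summand of $H^\bullet(\partial_RX,V_\epsilon)$.

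By Proposition 2.1(ii) and the Mayer–Vietoris spectral sequence, the $\Pi$-part of $H^{b-1}(\partial Y,V_\epsilon)$ is zero. Now use the exact sequence of the pair.

(b) Consider a point of $\partial Y$ in the face of a parabolic $R$. The normal coordinates there are $x_\delta=\mathbf a^{-\delta}$, where $\mathbf a$ is the split component and $\delta$ runs over the simple roots of $R$.

Each maximal parabolic $P_\delta\supset R$ gives a good hypersurface. By Lemma 4.2, the coefficients of $\Omega$ and all their derivatives have zero constant term along $P_\delta$ there. On a Siegel set, an automorphic form minus its constant term along $P_\delta$ is $O(\|\mathbf a\|^Cx_\delta^M)$ for every $M$, with $C$ independent of $M$ [MW2, I.2.10]. Apply this to the smallest $x_\delta$. Changing from invariant frames to coordinate frames costs only powers of the $x_\delta$. So $\Omega$ extends to a smooth form on $Y$ that is *flat*: it vanishes to infinite order along $\partial Y$.

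Near a boundary point, integration from $0$ in one normal coordinate contracts the complex of flat forms. It also contracts the subcomplex of forms that vanish near $\partial Y$. Both complexes are therefore fine resolutions of the extension by zero of $V_\epsilon$ from $X$ to $Y$. Both compute $H^\bullet(Y,\partial Y;V_\epsilon)$, compatibly with Hecke correspondences. Since $\Omega$ is a Hecke eigenform, (b) follows.

(c) Cover $\tilde X_N$ by finitely many Siegel sets of $H$. Consider a point in one of them, with torus coordinates $a_1,\dots,a_N$. Let $k$ be the largest index with $a_k\ge1$, or $0$ if there is none. Its image lies in a fixed Siegel set for the Borel subgroup of $G$ attached to the ordered basis
$$e_1,\dots,e_k,e_{N+1},e_{k+1},\dots,e_N.$$

The maximal parabolics containing this Borel subgroup belong to $\mathcal F$, and the finite component of our point lies in $H$. So the closure of $\iota(\tilde X_N)$ in $\bar X$ is a compact subset of $Y$. If some $a_i$ tends to $0$ or $\infty$, the image tends to the boundary. So $\iota$ is proper.

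Consequently, a subset of $X$ that is closed in $Y$ has compact preimage. This defines $\iota^*$ topologically, so it commutes with $\gamma$.

Flat forms pull back to rapidly decreasing forms. By the proof of (b), $\Omega=\Omega_0+d\eta$, where $\Omega_0$ vanishes near $\partial Y$ and $\eta$ is flat. Stokes's theorem gives $\int d(\iota^*\eta\wedge\Omega')=0$, which proves the last assertion. ∎

The same $Y$ serves for ${}^\gamma\Pi$ and ${}^\gamma(TW)={}^\gamma T\,{}^\gamma W$. Let $\tilde\Omega^\gamma$ be the resulting class. By (2.5) and Lemma 4.3(a),
$$\gamma\tilde\Omega=\beta^\epsilon(\Pi)\,\tilde\Omega^\gamma.\tag{4.1}$$

### 4.3. Unfolding

Put $\Pi''=\Pi'(N-1)$ and $\epsilon''=\epsilon\cdot\mathrm{sgn}^{N-1}$. The infinitesimal characters of $V(\Pi)^\vee$ and $V(\Pi'')$ are the first coordinates of the black and white points, both shifted by $-N/2$. They interlace. So there is a nonzero $H$-invariant form on $V(\Pi)\otimes V(\Pi'')$, unique up to scalars.

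Also $b_{N+1}+b_N=\dim\tilde X_N$, and $\epsilon\epsilon''\circ\det$ is the orientation character of $\tilde X_N$. We may therefore pair $\iota^*\tilde\Omega$ with $\Theta_{\Pi''}(W')$, formed with the sign $\epsilon''$. Multiply the result by the rational volume of the level of $H$, and call it $\langle TW,W'\rangle$.

Poincaré duality commutes with $\gamma$. So (4.1), (2.5) and (2.6) give
$$\gamma\langle TW,W'\rangle\approx\beta^\epsilon(\Pi)\beta^\epsilon(\Pi')\,\langle{}^\gamma(TW),{}^\gamma W'\rangle.\tag{4.2}$$

By Lemma 4.3(c), the pairing is a finite sum of values at $s=0$ of integrals
$$\int_{H(F)\backslash H(\mathbb A_F)}(T\varphi)(h)\,\varphi'(h)\,|\det h|^s\,dh,\qquad\varphi\in\mathcal A(\Pi),\ \varphi'\in\mathcal A(\Pi'').$$
These are entire in $s$, because $T\varphi$ decreases rapidly on $H(F)\backslash H(\mathbb A_F)$.

By Lemma 4.2 for the first family, $T\varphi$ is a cuspidal function on the mirabolic subgroup. It therefore has the usual Whittaker expansion there. For $\mathrm{Re}(s)\gg0$ the integral unfolds to the product of the local Rankin–Selberg integrals $Z_v(s)$; this needs only moderate growth of $\varphi'$. As usual, $W'$ is turned into a $\psi^{-1}$-Whittaker function by a diagonal matrix of alternating signs.

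*Finite places.* Put $Z_v^\circ(s)=Z_v(s)/L_v(s,\Pi\times\Pi')$, with rational Haar measures. For standard modules these quotients span $\mathbb C[q_v^{s},q_v^{-s}]$ [JPSS, §9]. So we can choose vectors with $Z_v^\circ(0)\ne0$ at the ramified places. Elsewhere take normalized spherical vectors. At $v\in S_0$, the operator $T$ multiplies the spherical integral by $\hat T_v(\mathrm{Sat}_v(\Pi'^\vee(-s)))$, which equals $1$ at $s=0$. Thus
$$Z(TW,W')=\prod_{v\nmid\infty}Z_v^\circ(0)\ne0 .$$

The coefficients of $Z_v(s)$, as a series in $q_v^{-s}$, are finite sums. Since $t_{N+1}=\mathrm{diag}(u^{-1}t_N,1)$, a change of variables gives
$$Z({}^\gamma(TW),{}^\gamma W')=\kappa(\omega_{\Pi'})\,\gamma\big(Z(TW,W')\big).\tag{4.3}$$

*Archimedean places.* We use [JLS, Thm. 1.6(b)]. Consider irreducible generic cohomological representations of $\mathrm{GL}_{N+1}$ and $\mathrm{GL}_N$ over $\mathbb R$ or $\mathbb C$, not necessarily essentially tempered, whose coefficient systems admit a nonzero invariant form. The theorem says that the normalized Rankin–Selberg integral induces a nonzero pairing on their bottom-degree cohomology, for signs compatible with the orientation.

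The archimedean $L$-factor is finite because $0$ is critical. Hence
$$\langle TW,W'\rangle\approx L(0,\Pi\times\Pi')\,Z(TW,W').$$
Insert this formula and its conjugate into (4.2), use (4.3), and cancel $\gamma(Z(TW,W'))$. This proves Theorem 4.1. ∎

## 5. The main theorems on special values

### 5.1. Proof of Theorem A

Apply Proposition 2.2(ii) to $\Pi_1=\pi$ and $\Pi_2=\pi'(m)^\vee$. Only a central critical value can vanish. If the centre is critical and is not the only critical point, then the next integer is critical too. Taking $m$ to be the centre, the proposition shows that $R=0$ if and only if $R^\gamma=0$. This proves (i).

For totally imaginary $F$, part (ii) is the theorem of [R], in the form given in §5.4 there.

So let $F$ have a real place, and let $n$ be even. By Lemma 1.1, choose models $\xi,\xi'$ such that $L(s,\xi\times\xi')$ is nonzero at $m$ and $m+1$. This function is a product of $nn'/2$ Hecke $L$-functions of the totally imaginary field $K$, which has degree $2d_F$. By [R], applied to these,
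$$[\mathcal R(m,\xi,\xi')]=[\Delta_K]^{nn'/2},\qquad[\Delta_K]=\pm1 .$$

By (2.6), the quotient of $\beta$'s in Proposition 2.2(ii) is $\approx r(\Pi_1)$. Here $r=1$ if $n'$ is even. If $n'$ is odd, then $r=\beta^\epsilon/\beta^{\epsilon\cdot\mathrm{sgn}}$ with $\epsilon=\epsilon_{\pi'(m)}$. The implied constants are the same for $(\pi,\pi')$ and $(\xi,\xi')$. Therefore
$$\gamma\big(\mathcal R(m,\pi,\pi')\big)=\frac{r(\pi)}{r(\xi)}\,[\Delta_K]^{nn'/2}\,\mathcal R(m,\pi,\pi')^\gamma .$$
For even $n'$ the factor is $1$, which gives (ii). For odd $n'$ it depends only on $\pi$, $\xi$ and $\epsilon$. One $\xi$ can be used for both $\pi'$ and $\pi''$, which gives (iii). ∎

### 5.2. Separation of variables

Call a pair $(\pi,\pi')$ of pure staircases *admissible* if $0$ is critical and one of the following holds:

- $\pi$ is cuspidal and $n\ge n'$;
- both members are monomial;
- one member is absent, in which case the $L$-function is $1$.

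**Proposition 5.1.** *Suppose that finitely many admissible pairs have a common completion $(\alpha,\alpha')$. After twisting the summands of $\alpha$ and $\alpha'$ by suitable finite-order characters trivial at infinity, each of the pairs satisfies*
$$\gamma\big(L(0,\pi\times\pi')\big)=c\,A(\pi)\,A'(\pi')\,L(0,{}^\gamma\pi\times{}^\gamma\pi').\tag{5.1}$$
*Here $c\ne0$ depends only on $\gamma,\pi_\infty,\pi'_\infty,\alpha,\alpha'$, and*
$$A(\pi)=\frac{\beta^\epsilon(\pi\boxplus\alpha)}{[L(0,\pi\times\alpha')]},\qquad A'(\pi')=\frac{\beta^\epsilon(\pi'\boxplus\alpha')\,\kappa(\omega_{\pi'})}{[L(0,\alpha\times\pi')]}.$$

*Proof.* We must arrange (D). Let $\rho$ be a summand of $\pi$, and let $j\in\{0,1\}$. We claim that $\mathrm{Sat}_v(\rho(-j))\not\subset\mathrm{Sat}_v(\pi'^\vee)$ for infinitely many $v$.

This is clear if $\rho$ has rank greater than $n'$. If $\pi$ is cuspidal and $n=n'$, failure would give $\pi(-j)\cong\pi'^\vee$ by [JS1], contradicting (1.1). In the monomial case, containment at a place that splits in $K$ forces $\phi(\varpi)=1$ for one of finitely many algebraic Hecke characters $\phi$ of $K$ with $\ell\ne0$. By Hecke's equidistribution theorem, such places have density zero. This proves the claim.

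Choose a nonempty finite set $S_0$ of unramified places containing a witness for each pair, each $\rho$ and each $j$. Twist the summands of $\alpha'$ so that, on $S_0$, the Satake parameters of $\alpha'^\vee$ avoid those of every $\pi$ and $\pi(-1)$. Then twist the summands of $\alpha$ so that the parameters of $\alpha$ and $\alpha(-1)$ avoid those of every $(\pi'\boxplus\alpha')^\vee$. Now (D) holds.

Apply Theorem 4.1, and split $L(0,\Pi\times\Pi')$ into four factors. The three auxiliary factors and their conjugates are nonzero, so we may divide by them. ∎

*Proof of Theorem B*(i) *and* (ii). By symmetry, assume that $n\ge n'$. Suppose we are in the **TR**-case with both ranks even, and $m$ is at distance greater than $1$ from the centre. Then Theorem A(ii) lets us move $m$ to distance $\frac12$ or $1$, through nonzero values only. This reduction also applies to (iii).

Replace $\pi'$ by $\pi'(m)$, so that the point is $0$. Lemma 3.1 gives a completion, and it serves for all pairs with the same archimedean components. Formula (5.1) gives (i). In the cross ratio, the factors $c$, $A$ and $A'$ cancel, which gives (ii). ∎

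### 5.3. Factorization in the CM-case

There are no signs in this case. Let $\pi_1,\pi_2$ be pure staircases, each cuspidal or monomial, with the same archimedean component, of regular highest weight and height $h$. For a character $\lambda$ such that $0$ is a non-central critical point of $L(s,\pi_1\otimes\lambda)$, put
$$f(\lambda)=\frac{[L(0,\pi_1\otimes\lambda)]}{[L(0,\pi_2\otimes\lambda)]}.$$
The position of $\lambda$ at $\nu$ is the number of points of $\pi_1$ to the right of its white point. Define the position of any other point in the same way.

Put $f_0=f(\lambda_0)$ and $f_{\nu,i}=f(\lambda_{\nu,i})/f_0$. Suppose $\Xi$ has $k$ points at each $\nu\in\Phi$, of which $s_i^\nu$ have position $i$. Put
$$\tilde f(\Xi)=f_0^{\,k}\prod_{\nu}\prod_{i\ge1}f_{\nu,i}^{\,s_i^\nu}.$$

**Proposition 5.2.**

(a) *$f(\lambda)=\tilde f(\lambda)$.*

(b) *For a completion of $(\pi_1,\pi')$ constructed as in Lemma 3.1, $A(\pi_1)/A(\pi_2)=\tilde f(\pi')$. For such a completion of $(\pi',\pi_1)$, $A'(\pi_1)/A'(\pi_2)=\tilde f(\pi')$.*

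*Proof.* (a) Two characters $\lambda,\lambda^*$ with the same positions have a common completion. By (5.1),
$$f(\lambda)=A(\pi_1)/A(\pi_2)=f(\lambda^*).$$
So $f$ is a function of the position vector in $\{0,\dots,n\}^\Phi$.

By regularity, every position vector is attained by a character $\lambda_1$ of height $h-1$. Take $\lambda_2$ of the same height, far to the right at every $\nu\in\Phi$. Exchange their exponents at one $\nu$, and at $\bar\nu$, to obtain $\lambda_3$ and $\lambda_4$.

The sums $\lambda_1\boxplus\lambda_2$ and $\lambda_3\boxplus\lambda_4$ have the same archimedean component. They form admissible pairs with $\pi_1$ and $\pi_2$, since a cuspidal representation of rank $1$ is monomial. So (5.1) gives
$$f(\lambda_1)f(\lambda_2)=f(\lambda_3)f(\lambda_4).$$
Splitting off one coordinate at a time proves (a).

(b) Let $\lambda$ be a black character such that $\pi_1\boxplus\lambda$ is a staircase. For $\lambda$ of height $\le h$, respectively $\ge h$, put
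$$e_+(\lambda)=\frac{[L(1,\pi_1\otimes\lambda^{-1})]}{[L(1,\pi_2\otimes\lambda^{-1})]},\qquad e_-(\lambda)=\frac{\kappa(\omega_{\pi_1})\,[L(1,\pi_1^\vee\otimes\lambda)]}{\kappa(\omega_{\pi_2})\,[L(1,\pi_2^\vee\otimes\lambda)]}.$$
Let $\alpha$ be a pure sum of characters such that $\pi_1\boxplus\alpha$ is a staircase. By Proposition 2.2(i) and (2.6),
$$\frac{\beta(\pi_1\boxplus\alpha)}{\beta(\pi_2\boxplus\alpha)}=\frac{\beta(\pi_1)}{\beta(\pi_2)}\prod_{\lambda\in\alpha}e_\pm(\lambda),$$
with the sign given by the height of $\alpha$.

By (a), $e_+(\lambda)$ is the value of $\tilde f$ on the black points of $\lambda$. By (a) for the contragredients, $e_-(\lambda)$ depends only on the positions of these points. Every position vector occurs at height $h$, where both formulas apply to $\alpha=\lambda$. So $e_-$ is also given by $\tilde f$. Hence
$$\frac{A(\pi_1)}{A(\pi_2)}=\frac{\beta(\pi_1)}{\beta(\pi_2)}\cdot\frac{\tilde f(\alpha)}{\tilde f(\alpha')}.$$

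The colours alternate. So in position $i$, the number of points of $\pi'\boxplus\alpha'$ minus the number of points of $\alpha$ is $1$ for $0<i<n$, and $0$ for $i=0,n$. It follows that
$$A(\pi_1)/A(\pi_2)=C\,\tilde f(\pi'),$$
with $C$ independent of $\pi'$ and of the completion. When $\pi'$ is absent, (5.1) gives $A(\pi_1)=A(\pi_2)$. So $C=1$.

For $A'$, apply the reflection $(p,q)\mapsto(\frac12-p,\frac12-q)$, which exchanges the colours. The difference of the counts is now $1$ in every position, and there is an extra constant $\kappa(\omega_{\pi_1}/\omega_{\pi_2})$. The same argument applies. ∎

*Proof of Theorem B*(iv). Suitable models exist by Lemma 1.1. Assume, as before, that $n\ge n'$ and $m=0$. The pairs $(\pi,\pi')$ and $(\xi,\xi')$ are admissible and have a common completion. By (5.1), the quotient $x=L(0,\pi\times\pi')/L(0,\xi\times\xi')$ satisfies
$$\gamma(x)=\frac{A(\pi)}{A(\xi)}\cdot\frac{A'(\pi')}{A'(\xi')}\,x^\gamma .$$
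Apply Proposition 5.2(b) to $(\pi,\xi)$, for which $f_0=[P_0(\pi)]$ and $f_{\nu,i}=[P_{\nu,i}(\pi)]$. Apply it likewise to $(\pi',\xi')$. This gives (iv). ∎

### 5.4. Twists

We prove Theorem B(iii), with the reductions of §5.2. For a pair $(\rho,\rho')$ for which $0$ is critical and non-central, put
$$t(\rho,\rho')=\frac{[L(0,(\rho\otimes\chi)\times\rho')]}{[L(0,\rho\times\rho')]}.$$

Let $\rho$ be cuspidal with model $\xi$. Let $\theta$ be elementary, of rank at most that of $\rho$, with $(\rho,\theta)$ satisfying (R). Apply (5.1) to the four pairs formed from $\{\rho,\xi\}$ and $\{\theta,\theta\otimes\chi\}$, after moving the point by Theorem A(ii) if necessary. This gives
$$t(\rho,\theta)=t(\xi,\theta).\tag{5.2}$$

By (5.1), it suffices to show that $[\mathcal G(\chi)]$ equals either $A(\pi\otimes\chi)/A(\pi)$ or $A'(\pi'\otimes\chi)/A'(\pi')$.

*The* **CM**-*case.* Choose non-central characters $\theta_1,\dots,\theta_{n'}$ whose positions, taken together, are those of $\pi'$. Let $\xi=\boxplus\,\xi_i$ be a model of $\pi$. By Proposition 5.2 for $(\pi\otimes\chi,\pi)$, and by (5.2),
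$$\frac{A(\pi\otimes\chi)}{A(\pi)}=\prod_jt(\pi,\theta_j)=\prod_{i,j}t(1,\xi_i\theta_j).$$

The characters $\xi_i\theta_j$ satisfy the counting condition in (iii). By Proposition 5.2(a) for the pair $(\chi,1)$, the product depends only on those counts. So it equals $[\mathcal G(\chi)]$.

The same proposition shows that $t(1,\phi\chi^a)$ is independent of $a$. If $\chi$ has order $k$, the product of these factors over $0\le a<k$ telescopes to $1$. So $\mathcal G(\chi)^k\sim1$, and $\mathcal G(\chi)$ is algebraic.

*The* **TR**-*case.* Write $\kappa=\kappa(\chi)$. For a dihedral $\theta$ and a character $\lambda$, Theorem 4.1 with $N=1$ gives $t(\theta,\lambda)=\kappa$. For two dihedral representations induced from $K$, the Rankin–Selberg $L$-function is a product of two dihedral $L$-functions. So $t(\theta,\theta')=\kappa^2$.

By (5.2), for $\rho$ cuspidal, $\theta$ elementary and $(\rho,\theta)$ satisfying (R),
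$$t(\rho,\theta)=\kappa^{\,\mathrm{rk}\rho\cdot\mathrm{rk}\theta/2}.\tag{5.3}$$

Suppose first that $\pi$ has no $\ell_i^\tau\in\{2,3\}$. Then (5.3) applies to $\pi$ or $\pi^\vee$ paired with any summand of the completion, or with a Tate twist of such a summand or of its dual.

Write $\alpha=\alpha_+\boxplus\alpha_-$, of ranks $k_+$ and $k_-$, where $\alpha_+$ collects the summands of purity weight greater than $w$. Apply Proposition 2.2(i) to $\alpha_+\boxplus(\pi\boxplus\alpha_-)$, and then to its second block. By (2.6) and (5.3), twisting $\pi$ by $\chi$ multiplies $\beta^\epsilon(\pi\boxplus\alpha)$ by $\kappa^e$, where
$$e=\frac{n(n-1)}2+\frac{nk_-}2+\Big(nk_+-\frac{nk_+}2\Big)=\frac{n(n+k_++k_--1)}2=\frac{nN}2 .$$
So $A(\pi)$ is multiplied by $\kappa^{nN/2-n(N-n')/2}=\kappa^{nn'/2}$.

Otherwise $\pi'$ has no $\ell_j'^{\,\tau}\in\{2,3\}$. The same computation shows that twisting $\pi'$ multiplies $A'(\pi')$ by $\kappa$ to the power
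$$\frac{n'(N-1)}2+n'-\frac{n'(N+1-n)}2=\frac{nn'}2 .$$
This completes the proof of Theorem B. ∎

### 5.5. Proof of the Corollary

We may assume that $\varrho$ is irreducible. Finite nilpotent groups are monomial, and their subgroups are subnormal. So $\varrho=\mathrm{Ind}_E^F\chi$, where $E/F$ is a tower of cyclic extensions of prime degree.

By [AC], $\pi$ and $\pi'$ have base changes to each field in the tower. These are pure staircases, and their pairs of cuspidal summands satisfy (R). All the fields are totally imaginary, and all the values at $m$ are nonzero.

By Theorem B(iii) over $E$, the value
$$L(m,\pi\times\pi'\otimes\varrho)=L(m,(\pi_E\otimes\chi)\times\pi'_E)$$
is an algebraic multiple of $L(m,\pi_E\times\pi_E')$. For a step $E_2/E_1$ of the tower, the value over $E_2$ is the product of $[E_2:E_1]$ finite-order twists of the value over $E_1$. Apply Theorem B(iii) at each step. ∎

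### 5.6. The regularity condition

Theorem 4.1 holds for all weights. Condition (R) serves to keep the auxiliary $L$-values away from the centre.

Suppose that $(p,q)$ and $(p+1,q-1)$ are exponents of $\pi$, with no point of $\pi'$ between them. The only white point that can separate them is $(p+\frac12,q-\frac12)$, and it has the same height as $\pi$. An auxiliary central value of $\pi$ is then unavoidable. Removing (R) by this method would require a non-vanishing theorem for central values of twists of $\mathrm{GL}_n$ with a prescribed infinity type. We do not know such a theorem in general.
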